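\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Rrr}{\mathbb{R}}
\newcommand{\Zzz}{\mathbb{Z}}
\newcommand{\Fff}{\mathbb{F}}
\newcommand{\Eee}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Toric arrangements and small triangulations of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We triangulate the $n$-dimensional torus with fewer than $1.9996^{n}$
vertices for all large $n$. Hence the K\"uhnel--Lassmann triangulations,
which have $2^{n+1}-1$ vertices, miss the minimum by an exponential factor.
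Our triangulations refine toric arrangements, and we show that every
triangulation of this kind has exponentially many vertices.
\end{abstract}

\section{Introduction}
\label{section_introduction}

One of the oldest questions in combinatorial topology asks how many
vertices are needed to triangulate a given manifold. The answer is known
for spheres and for surfaces, but for few other families. In this paper we
consider the $n$-dimensional torus $T^{n}$. Let $N(n)$ denote the least
number of vertices of a simplicial complex homeomorphic to $T^{n}$.

The triangle and the torus of M\"obius give $N(1)=3$ and $N(2)=7$. In 1988
K\"uhnel and Lassmann~\cite{Kuhnel_Lassmann} placed these two complexes in
an infinite series and so proved that
$$ N(n) \leq 2^{n+1}-1 . $$
Triangulations with $31$ vertices in dimension $4$ and with $511$ vertices
in dimension $8$ were later studied by Grigis~\cite{Grigis} and by Dartois
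and Grigis~\cite{Dartois_Grigis}, and Brehm and
K\"uhnel~\cite{Brehm_Kuhnel} investigated lattice triangulations in
dimension $3$. To our knowledge no triangulation with fewer than
$2^{n+1}-1$ vertices has been found in any dimension, and whether one
exists is a long-standing problem. For background see the surveys of
Lutz~\cite{Lutz} and Datta~\cite{Datta}. In the other direction, the cup
product gives $N(n) \geq (n+1)(n+2)/2$;
see~\cite{Arnoux_Marin,Govc_Marzantowicz_Pavesic}. For real projective
space, where the classical triangulations are also of exponential size,
Adiprasito, Avvakumov and Karasev~\cite{Adiprasito_Avvakumov_Karasev}
found triangulations of subexponential size.

We show that the K\"uhnel--Lassmann bound is not the minimum, and that even
its base $2$ is too large. More precisely, we prove that
$$ N(n) < 2^{n} \quad \text{for all } n \geq 4 \cdot 10^{6}
   \qquad \text{and} \qquad
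   \lim_{n \to \infty} N(n)^{1/n} < 1.9996 ; $$
see Theorem~\ref{theorem_main} and Corollary~\ref{corollary_limit}.

Our starting point is the idea of Ehrenborg, Readdy and
Slone~\cite{Ehrenborg_Readdy_Slone} that subdivisions of the torus should
be produced by hyperplane arrangements, and studied by lifting them to
periodic arrangements in Euclidean space. Their goal was to count faces and
flags, and graphical arrangements were among their examples. From this
viewpoint the K\"uhnel--Lassmann complex is the graphical arrangement of a
complete graph, placed on a well-chosen torus. We use instead the graphical
arrangement of a disjoint union of $81$ complete graphs. Its regions are
products of simplices, so we are free to choose both the torus and the way
in which the regions are triangulated.

The main new ingredient is a triangulation of a product of simplices in
which no edge moves far in all of the factors at once. Its prototype is the
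classical dissection of the cube into five tetrahedra, which avoids all
four long diagonals. Once every edge is short in some factor, a binary code
supplies a torus of small volume on which the periodic triangulation is
still a simplicial complex. Two earlier ideas are close to this one.
The construction in~\cite{Adiprasito_Avvakumov_Karasev} also works by
forcing the two ends of each edge to have something in common, in that case
an element of their supports. Haiman~\cite{Haiman} and Orden and
Santos~\cite{Orden_Santos} used products to turn a saving in low dimension
into an exponential saving in the number of simplices needed for the cube.

We also give two lower bounds. The first says that $2^{n+1}-1$ is optimal
for unimodular triangulations, which explains why a different kind of
triangulation is needed. The second says that a triangulation refining an
essential toric arrangement has at least $(\sqrt{5}/2)^{n}/\sqrt{n+1}$
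vertices. We do not determine whether $N(n)$ itself grows exponentially,
and our method says nothing about small dimensions. These questions and a
few others close the paper.

\section{Preliminaries}
\label{section_preliminaries}

We write $[\ell] = \{1, \ldots, \ell\}$. For a subset $S$ of $[\ell]$ let
$\one_{S}$ denote its indicator vector in $\Rrr^{\ell}$, and let
$\one = \one_{[\ell]}$. All lattices have full rank.

\subsection{Toric arrangements and triangulations}

Let $\Lambda$ be a lattice in $\Rrr^{n}$, so that $\Rrr^{n}/\Lambda$ is an
$n$-dimensional torus. A {\em toric hyperplane} is a subset of this torus
whose inverse image in $\Rrr^{n}$ has the form
$\{x : a(x) - b \in \Zzz\}$, where $b$ is real and $a$ is a linear
functional with $a(\Lambda) = \Zzz$. A {\em toric arrangement} is a finite
collection of toric hyperplanes. It is {\em essential} if the functionals
$a$ span the dual space. The inverse images of its members form a periodic
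hyperplane arrangement in $\Rrr^{n}$. Conversely, a locally finite
arrangement that is invariant under $\Lambda$ descends to a toric
arrangement. We refer to~\cite[Section~3]{Ehrenborg_Readdy_Slone} for more
details.

Suppose that $\widetilde{\Delta}$ is a locally finite triangulation of
$\Rrr^{n}$ by affine simplices which is invariant under $\Lambda$. If the
quotient $\Delta = \widetilde{\Delta}/\Lambda$ is a simplicial complex, we
call it a {\em linear triangulation} of the torus. Its vertex links are
those of $\widetilde{\Delta}$, so it is a combinatorial manifold. We say
that $\Delta$ {\em refines} a toric arrangement if each of the toric
hyperplanes is a subcomplex. The following standard criterion lets us work
entirely in $\Rrr^{n}$.

\begin{lemma}
Assume that for each vertex $u$ of $\widetilde{\Delta}$, the vertices equal
or adjacent to $u$ belong to distinct $\Lambda$-orbits. Then
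$\widetilde{\Delta}/\Lambda$ is a linear triangulation of
$\Rrr^{n}/\Lambda$.
\label{lemma_quotient}
\end{lemma}
\begin{proof}
Let $\Delta$ be the abstract simplicial complex whose vertices are the
orbits of vertices and whose faces are the images of the simplices of
$\widetilde{\Delta}$. By assumption the simplicial map
$\widetilde{\Delta} \to \Delta$ is injective on each simplex. Suppose two
simplices have the same image. After translating one of them by an element
of $\Lambda$, they share a vertex $u$. All of their vertices are then equal
or adjacent to $u$, so the two simplices coincide. Hence the induced map
$\Rrr^{n}/\Lambda \to |\Delta|$ is a continuous bijection. By compactness
it is a homeomorphism.
\end{proof}

Given two simplicial complexes with linearly ordered vertex sets, the
staircase triangulation of their product introduces no new vertices;
see~\cite[Section~6.2]{De_Loera_Rambau_Santos}. Thus
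\begin{equation}
     N(m+n) \leq N(m) \cdot N(n) .
\label{equation_product}
\end{equation}
If both factors are linear triangulations refining essential toric
arrangements, then so is the product.

\subsection{The graphical arrangement of the complete graph}

For $\ell \geq 2$ let $W = \Rrr^{\ell}/\Rrr\one$, a vector space of
dimension $\ell-1$, and let $L$ be the image of $\Zzz^{\ell}$ in $W$. The
periodic graphical arrangement of the complete graph $K_{\ell}$ consists of
the hyperplanes
$$   x_{i} - x_{j} = m, \qquad 1 \leq i < j \leq \ell, \quad m \in \Zzz . $$
It is well known that this arrangement cuts $W$ into simplices, called
{\em alcoves}, and that its vertex set is $L$; see for
instance~\cite{Lam_Postnikov}. The vertices of an alcove are
\begin{equation}
     v + \one_{\{\pi(1), \ldots, \pi(i)\}}, \qquad 0 \leq i \leq \ell-1 ,
\label{equation_alcove}
\end{equation}
for some $v \in L$ and some permutation $\pi$ of $[\ell]$.

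The {\em type} $t(v) \in \{0, 1, \ldots, \ell-1\}$ of a vertex $v$ is the
sum of its coordinates modulo $\ell$. By~\eqref{equation_alcove} an alcove
has exactly one vertex of each type. The vertices of type $0$ form the
image of the root lattice
$$   Q = \{\lambda \in \Zzz^{\ell} : \lambda_{1} + \cdots + \lambda_{\ell} = 0\} . $$
The map $Q \to W$ is injective, and we regard $Q$ as a sublattice of $L$ of
index $\ell$. Since $-\one_{S} = \one_{[\ell]-S}$ in $W$,
equation~\eqref{equation_alcove} also gives the next lemma.

\begin{lemma}
Let $u$ and $v$ be vertices, possibly equal, of a common alcove. Let
$p \in \{0, \ldots, \ell-1\}$ be the residue of $t(v)-t(u)$ modulo $\ell$.
Then $v - u = \one_{S}$ in $W$ for a subset $S$ of $[\ell]$ of size $p$.
\label{lemma_alcove}
\end{lemma}

\begin{example}
The map $v \mapsto \sum_{i} 2^{i-1} v_{i}$ is a well-defined homomorphism
from $L$ onto the cyclic group of order $2^{\ell}-1$. It takes distinct
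values on the vectors $\one_{S}$, where $S$ is a proper subset of $[\ell]$.
Let $\Lambda$ be its kernel. By Lemmas~\ref{lemma_quotient}
and~\ref{lemma_alcove} the alcoves triangulate $W/\Lambda$ with
$2^{\ell}-1$ vertices. For $n = \ell-1$ this is the K\"uhnel--Lassmann
triangulation of $T^{n}$.
\label{example_Kuhnel_Lassmann}
\end{example}

\subsection{Height functions}

Let $P$ be a polytope and let $h$ be a real-valued function on its
vertices. Lift each vertex $c$ to the height $h(c)$. The lower faces of the
convex hull of the lifted points project to a subdivision of $P$ that has
no new vertices. For a dense set of functions $h$ this subdivision is a
triangulation; see~\cite[Chapter~2]{De_Loera_Rambau_Santos}. If $c$ and
$c'$ span an edge of the triangulation, then there is an affine function
that is at most $h$ at every vertex of $P$ and equals $h$ at $c$ and $c'$.

\subsection{Binary codes}

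The {\em weight} of a vector in $\Fff_{2}^{\ell}$ is its number of non-zero
entries. Let $E$ denote the subspace of vectors of even weight. It has
dimension $\ell-1$, and reduction modulo $2$ maps $Q$ onto $E$. We need one
case of the Gilbert--Varshamov bound~\cite{MacWilliams_Sloane}.

\begin{lemma}[Gilbert--Varshamov]
There is a subspace $C$ of $E$ with $|C| \geq 2^{0.029\ell - 1}$ in which
every non-zero vector has weight greater than $2\ell/5$.
\label{lemma_code}
\end{lemma}
\begin{proof}
Let $C$ be maximal among the subspaces of $E$ satisfying the weight
condition. Each coset of $C$ in $E$ contains a vector of weight at most
$2\ell/5$, since otherwise it could be adjoined to $C$. Hence
$$   \frac{2^{\ell-1}}{|C|}
     \leq \sum_{i \leq 2\ell/5} \binom{\ell}{i}
     \leq 2^{H(2/5) \cdot \ell} , $$
where $H$ is the binary entropy function. Finally,
$H(2/5) = 0.97095\ldots < 0.971$.
\end{proof}

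\section{Products of simplices}
\label{section_products}

\subsection{Opposed words}

Let $X$ be a finite alphabet which is partitioned into non-empty
{\em classes} $X_{1}, \ldots, X_{q}$. Let $\sigma_{X}$ be the simplex whose
vertices are the unit vectors of $\Rrr^{X}$. We identify the vertices of
the product $\sigma_{X}^{k}$ with the words $c = c_{1} \cdots c_{k}$ in
$X^{k}$.

\begin{definition}
Two words $c$ and $c'$ in $X^{k}$ are {\em opposed} if for every position
$j$ the letters $c_{j}$ and $c'_{j}$ lie in different classes. A
{\em mixture} of two opposed words is a random word $d$ such that for every
$j$ the letter $d_{j}$ equals $c_{j}$ with probability $1/2$ and $c'_{j}$
with probability $1/2$. A function $h : X^{k} \to \Rrr$ {\em undercuts} the
pair $c, c'$ if there is a mixture $d$ with
\begin{equation}
     \Eee[h(d)] < \frac{h(c) + h(c')}{2} .
\label{equation_undercut}
\end{equation}
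\end{definition}

No independence between the letters of a mixture is assumed. The
{\em trivial} mixture equals each of $c$ and $c'$ with probability $1/2$,
and it gives equality in~\eqref{equation_undercut}.

\begin{lemma}
If some function $h : X^{k} \to \Rrr$ undercuts every opposed pair, then
$\sigma_{X}^{k}$ has a triangulation without new vertices in which no edge
joins two opposed words.
\label{lemma_undercut}
\end{lemma}
\begin{proof}
The hypothesis consists of finitely many strict inequalities, so it
survives a small perturbation of $h$. Thus we may assume that $h$ induces a
triangulation. Suppose that two opposed words $c$ and $c'$ span an edge.
Choose an affine function $a$ that is at most $h$ at every vertex and
equals $h$ at $c$ and $c'$. Viewed as a random point of $\sigma_{X}^{k}$,
every mixture $d$ has mean $(c+c')/2$. Therefore
$$   \Eee[h(d)] \geq \Eee[a(d)] = \frac{a(c)+a(c')}{2}
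                = \frac{h(c)+h(c')}{2} , $$
contradicting~\eqref{equation_undercut}.
\end{proof}

\begin{example}
Let $X = \{+1,-1\}$, with each letter forming its own class. Then
$\sigma_{X}^{3}$ is the cube and the opposed pairs are its four long
diagonals. The function $h(c) = c_{1} c_{2} c_{3}$ has average $0$ on each
such pair. The uniform distribution on the four words with $h = -1$ is a
mixture of every one of these pairs, so $h$ undercuts them all. The induced
triangulation is the dissection of the cube into five tetrahedra.
\label{example_cube}
\end{example}

\subsection{Adding one class at a time}

Our first step extends Example~\ref{example_cube}. It disposes of the
opposed pairs that are not yet undercut, provided that they form a
bipartite graph.

\begin{lemma}
Let $g : X^{k} \to \Rrr$ and $s : X^{k} \to \{+1,-1\}$ be functions such
that $g$ undercuts every opposed pair $c, c'$ with $s(c) = s(c')$. Then
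there is a function $h : X^{3k} \to \Rrr$ that undercuts every opposed
pair.
\label{lemma_triple}
\end{lemma}
\begin{proof}
Choose $\delta > 0$ so that every opposed pair $c, c'$ in $X^{k}$ with
$s(c) = s(c')$ has a mixture $d$ satisfying
$\Eee[g(d)] \leq (g(c)+g(c'))/2 - \delta$. Write a word of $X^{3k}$ as a
triple $(c^{1},c^{2},c^{3})$ of words of length $k$, and define
$$   h(c^{1},c^{2},c^{3})
   = g(c^{1}) + g(c^{2}) + g(c^{3})
     + \frac{\delta}{3} \cdot s(c^{1}) \, s(c^{2}) \, s(c^{3}) . $$
Let $(b^{1},b^{2},b^{3})$ and $(c^{1},c^{2},c^{3})$ be opposed. Then
$b^{i}$ and $c^{i}$ are opposed for each $i$.

First assume that $s(b^{i}) = s(c^{i})$ for some $i$. Let $d^{i}$ be a
mixture of $b^{i}$ and $c^{i}$ that saves at least $\delta$. For the other
two indices use the trivial mixtures, and choose all three independently.
Compared with the average over the given pair, the expected value of the
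first three terms of $h$ drops by at least $\delta$. The expected value of
the last term rises by at most $2\delta/3$. Hence the pair is undercut.

Now assume that $s(b^{i}) = -s(c^{i})$ for all three indices. Then the last
term of $h$ has average $0$ on the given pair. Exactly four of the eight
words $(d^{1},d^{2},d^{3})$ with $d^{i} \in \{b^{i},c^{i}\}$ satisfy
$s(d^{1}) s(d^{2}) s(d^{3}) = -1$. Choose one of these four uniformly at
random. Each $d^{i}$ is uniformly distributed on $\{b^{i},c^{i}\}$, so this
is a mixture, and the first three terms of $h$ keep their average. The last
term is always $-\delta/3$. Again the pair is undercut.
\end{proof}

The second step produces such a bipartition when a new class is added to
the alphabet.

\begin{lemma}
Let $q \geq 2$ and $Y = X_{1} \cup \cdots \cup X_{q-1}$. Suppose that
$h : Y^{k} \to \Rrr$ undercuts every opposed pair in $Y^{k}$. Then there
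are functions $g$ and $s$ on $X^{k}$ satisfying the hypothesis of
Lemma~\ref{lemma_triple}.
\label{lemma_new_class}
\end{lemma}
\begin{proof}
Let $M$ be larger than every value of $h$. For $c \in Y^{k}$ set
$g(c) = h(c)$ and $s(c) = +1$. For a word $c$ containing a letter from
$X_{q}$ set $g(c) = M$ and $s(c) = -1$.

Let $c$ and $c'$ be opposed. If $s(c) = s(c') = +1$, then every mixture of
the pair takes its values in $Y^{k}$. Hence $g$ undercuts the pair because
$h$ does.

Suppose that $s(c) = s(c') = -1$. Since the words are opposed, in each
position at most one of the letters $c_{j}$ and $c'_{j}$ belongs to
$X_{q}$. Exchange these two letters in every position where
$c'_{j} \in X_{q}$. This yields two words $e$ and $e'$, where $e$ contains
a letter from $X_{q}$ and $e'$ lies in $Y^{k}$. The uniform distribution on
$\{e,e'\}$ is a mixture of $c$ and $c'$, and
$$   \frac{g(e)+g(e')}{2} = \frac{M + h(e')}{2}
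     < M = \frac{g(c)+g(c')}{2} . \qedhere $$
\end{proof}

Together these lemmas give the triangulation we need.

\begin{theorem}
Let $X$ be a finite alphabet partitioned into $q$ classes, and let
$k = 3^{q-1}$. Then the product of simplices $\sigma_{X}^{k}$ has a
triangulation without new vertices such that for every edge $\{c,c'\}$
there is a position $j$ where $c_{j}$ and $c'_{j}$ lie in the same class.
\label{theorem_product}
\end{theorem}
\begin{proof}
By Lemma~\ref{lemma_undercut} it is enough to find a function on $X^{k}$
that undercuts every opposed pair. When $q = 1$ there are no opposed pairs.
Lemmas~\ref{lemma_new_class} and~\ref{lemma_triple} pass from $q-1$ classes
to $q$ classes while tripling the length of the words. The result follows
by induction on $q$.
\end{proof}

It is essential for what follows that $k$ depends only on the number of
classes and not on the size of the alphabet.

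\section{Triangulations of the torus}
\label{section_torus}

\subsection{Triangulating the regions}

Throughout this section let $\ell \geq 5$ and $k = 81$. Partition the set
of types $X = \{0, 1, \ldots, \ell-1\}$ into five non-empty intervals, each
having at most $\lceil \ell/5 \rceil$ elements, and take these intervals as
the classes. Two types in the same class differ by less than $\ell/5$. Let
$\TT$ be a triangulation of $\sigma_{X}^{k}$ given by
Theorem~\ref{theorem_product} with $q = 5$.

Let $\HH$ be the periodic graphical arrangement of the disjoint union of
$k$ copies of $K_{\ell}$. This is an arrangement in the space $W^{k}$ of
dimension $k(\ell-1)$. Its closed regions are the products of $k$ alcoves
and its vertex set is $L^{k}$. We write a vertex as
$v = (v^{1}, \ldots, v^{k})$ with $v^{j} \in L$, and assign to it the word
$t(v) = t(v^{1}) \cdots t(v^{k})$ in $X^{k}$. Translation by an element of
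$Q^{k}$ preserves $\HH$ and does not change this word.

\begin{proposition}
There is a triangulation $\widetilde{\Delta}$ of $W^{k}$ with vertex set
$L^{k}$ that refines $\HH$, is invariant under $Q^{k}$, and has the
following property. Whenever $u$ and $v$ are equal or adjacent, there is an
index $j$ such that $|t(u^{j}) - t(v^{j})| < \ell/5$.
\label{proposition_periodic}
\end{proposition}
\begin{proof}
Each alcove has one vertex of each type. Hence on every closed region of
$\HH$ the map $t$ extends to an affine isomorphism onto $\sigma_{X}^{k}$.
Triangulate the region by the inverse image of $\TT$. If two regions meet
in a face $F$, then the two isomorphisms agree on the vertices of $F$, and
therefore on all of $F$. They send $F$ to a face of $\sigma_{X}^{k}$, which
is a subcomplex of $\TT$. Thus the triangulations of the regions fit
together into a triangulation $\widetilde{\Delta}$ of $W^{k}$. It is
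invariant under $Q^{k}$ because $t$ is.

If $u$ and $v$ are equal or adjacent, then $t(u)$ and $t(v)$ are equal or
span an edge of $\TT$. In both cases the two words have letters from the
same class in some position.
\end{proof}

We next examine the translations that carry one neighbor of a vertex to
another. For $\lambda^{j} \in Q$ let $\overline{\lambda^{j}} \in E$ denote
its reduction modulo $2$.

\begin{lemma}
Let $\lambda = (\lambda^{1}, \ldots, \lambda^{k})$ belong to $Q^{k}$.
Suppose that each of the vertices $v$ and $v + \lambda$ is equal or
adjacent to a vertex $u$ in $\widetilde{\Delta}$. Then
\begin{enumerate}
\item[(i)] every entry of every $\lambda^{j}$ is $0$, $1$ or $-1$, and
\item[(ii)] for some index $j$ the vector $\overline{\lambda^{j}}$ has
weight less than $2\ell/5$.
\end{enumerate}
\label{lemma_two_steps}
\end{lemma}
\begin{proof}
Fix an index $j$, and let $p_{j}$ be the residue of
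$t(v^{j}) - t(u^{j})$ modulo $\ell$. Since $u$ and $v$ lie in a common
closed region, $u^{j}$ and $v^{j}$ are vertices of a common alcove. The
same holds for $u^{j}$ and $v^{j} + \lambda^{j}$. Moreover, $v^{j}$ and
$v^{j}+\lambda^{j}$ have the same type. By Lemma~\ref{lemma_alcove} there
are subsets $S_{j}$ and $S'_{j}$ of $[\ell]$, both of size $p_{j}$, such
that in $W$ we have
$$   v^{j} - u^{j} = \one_{S_{j}}
     \qquad \text{and} \qquad
     v^{j} + \lambda^{j} - u^{j} = \one_{S'_{j}} . $$
The vectors $\lambda^{j}$ and $\one_{S'_{j}} - \one_{S_{j}}$ both belong to
$Q$ and have the same image in $W$. Hence they are equal, which proves~(i).

The weight of $\overline{\lambda^{j}}$ is the size of the symmetric
difference of $S_{j}$ and $S'_{j}$. This is at most $2p_{j}$. Passing to
complements shows that it is also at most $2(\ell-p_{j})$. For the index
$j$ given by Proposition~\ref{proposition_periodic} we have
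$$   \min(p_{j}, \ell-p_{j}) \leq |t(u^{j}) - t(v^{j})| < \ell/5 , $$
and (ii) follows.
\end{proof}

\subsection{Choosing the torus}

Let $C$ be the code of Lemma~\ref{lemma_code}. Define the lattice
$$   \Lambda
   = \left\{ \lambda \in Q^{k} \: : \:
       \overline{\lambda^{1}} = \overline{\lambda^{2}} = \cdots
       = \overline{\lambda^{k}} \in C \right\} . $$
In the language of coding theory, this is
Construction~A~\cite{Conway_Sloane} applied to the $k$-fold repetition of
$C$ and intersected with $Q^{k}$.

\begin{proposition}
The quotient $\widetilde{\Delta}/\Lambda$ is a linear triangulation of a
torus of dimension $k(\ell-1)$. It refines an essential toric arrangement,
and its number of vertices is
$$   \frac{\ell^{k} \cdot 2^{k(\ell-1)}}{|C|} . $$
\label{proposition_torus}
\end{proposition}
\begin{proof}
We verify the hypothesis of Lemma~\ref{lemma_quotient}. Suppose that
$\lambda \in \Lambda$ and that both $v$ and $v+\lambda$ are equal or
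adjacent to $u$. All of the vectors $\overline{\lambda^{j}}$ are equal to
one codeword $z \in C$. By Lemma~\ref{lemma_two_steps}~(ii) the weight of
$z$ is less than $2\ell/5$, so $z = 0$. Thus all entries of $\lambda$ are
even. By Lemma~\ref{lemma_two_steps}~(i) we conclude that $\lambda = 0$.

The triangulation refines the image of $\HH$ in $W^{k}/\Lambda$, which is
an essential toric arrangement. The number of vertices is the index of
$\Lambda$ in $L^{k}$. The index of $Q^{k}$ in $L^{k}$ is $\ell^{k}$.
Reduction modulo $2$ maps $Q^{k}$ onto $E^{k}$, and $\Lambda$ is the
inverse image of a subspace with $|C|$ elements. Hence the index of
$\Lambda$ in $Q^{k}$ is $2^{k(\ell-1)}/|C|$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}
For $n \geq 324$ the torus $T^{n}$ has a linear triangulation that refines
an essential toric arrangement and has at most
$$   4 \cdot n^{81} \cdot 2^{(1 - 0.029/81) \cdot n} $$
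vertices. For $n \geq 4 \cdot 10^{6}$ this triangulation has fewer than
$2^{n}$ vertices. In particular, the K\"uhnel--Lassmann triangulation is
not vertex-minimal in any of these latter dimensions.
\label{theorem_main}
\end{theorem}
\begin{proof}
Write $n = 81(\ell-1) + r$ with $0 \leq r \leq 80$. Then $\ell \geq 5$ and
$n/81 < \ell \leq n$. Take the triangulation of
Proposition~\ref{proposition_torus}. If $r > 0$, form its staircase product
with the triangulation of $T^{r}$ in
Example~\ref{example_Kuhnel_Lassmann}. By Lemma~\ref{lemma_code} the number
of vertices is at most
\begin{equation}
     2^{r+1} \cdot \frac{\ell^{81} \cdot 2^{81(\ell-1)}}{2^{0.029\ell-1}}
   = 2^{n+2} \cdot \ell^{81} \cdot 2^{-0.029\ell} .
\label{equation_count}
\end{equation}
This gives the first bound. If $n \geq 4 \cdot 10^{6}$ then
$\ell > 49000$. The function $0.029\ell - 81 \log_{2} \ell$ is increasing
for $\ell \geq 5000$, and at $\ell = 49000$ it exceeds
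$1421 - 81 \cdot 16 = 125$. Hence the right-hand side
of~\eqref{equation_count} is less than $2^{n}$.
\end{proof}

\begin{corollary}
The limit of $N(n)^{1/n}$ exists and is less than $1.9996$.
\label{corollary_limit}
\end{corollary}
\begin{proof}
The limit exists by~\eqref{equation_product} and Fekete's lemma. By
Theorem~\ref{theorem_main} it is at most
$2^{1-0.029/81} = 1.99950\ldots$.
\end{proof}

The same bound holds for the covering type of $T^{n}$ in the sense of
Karoubi and Weibel~\cite{Karoubi_Weibel}, since the open vertex stars of a
triangulation form a good cover.

\section{Lower bounds}
\label{section_lower}

In this section $f_{0}$ and $f_{1}$ denote the numbers of vertices and
edges of a linear triangulation of $\Rrr^{n}/\Lambda$. Since the
triangulation is a simplicial complex, we have
$f_{1} \leq \binom{f_{0}}{2}$.

\subsection{Unimodular triangulations}

Call a linear triangulation {\em unimodular} if its lifted vertices lie in
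a lattice $\Gamma$ containing $\Lambda$, and the edges at a vertex of any
$n$-dimensional simplex form a basis of $\Gamma$. The triangulation of
Example~\ref{example_Kuhnel_Lassmann} is unimodular, and so is any
staircase triangulation of the regions of $\HH$. The next observation is
presumably known.

\begin{proposition}
A unimodular triangulation of $T^{n}$ has at least $2^{n+1}-1$ vertices.
\label{proposition_unimodular}
\end{proposition}
\begin{proof}
A point of $\Gamma$ has integer barycentric coordinates in any simplex
containing it, so it is a vertex. A point of $\frac{1}{2}\Gamma$ has
barycentric coordinates in $\frac{1}{2}\Zzz$, so it is a vertex or the
midpoint of an edge. Conversely, all vertices and midpoints of edges belong
to $\frac{1}{2}\Gamma$. Counting these points on the torus gives
$f_{0} + f_{1} = 2^{n} f_{0}$. Therefore
$2^{n} - 1 = f_{1}/f_{0} \leq (f_{0}-1)/2$.
\end{proof}

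Our construction escapes this bound because of simplices such as the
central tetrahedron in Example~\ref{example_cube}, which has twice the
unimodular volume.

\subsection{Refinements of toric arrangements}

Without unimodularity the center of a face of the arrangement need not lie
on an edge. It still forces a nearby vertex or edge to leave many of the
hyperplanes.

\begin{theorem}
A linear triangulation of $T^{n}$ that refines an essential toric
arrangement satisfies
$$   f_{0} + f_{1} \geq \frac{(5/4)^{n}}{n+1}
     \qquad \text{and hence} \qquad
     f_{0} \geq \frac{(\sqrt{5}/2)^{n}}{\sqrt{n+1}} . $$
\label{theorem_lower}
\end{theorem}
\begin{proof}
Choose toric hyperplanes $H_{1}, \ldots, H_{n}$ of the arrangement whose
functionals are linearly independent. There are affine coordinates
$y_{1}, \ldots, y_{n}$ on $\Rrr^{n}$ in which $H_{i}$ lifts to the set
$\{y : y_{i} \in \Zzz\}$. For a vertex or an edge $\rho$ of the
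triangulation, let $F(\rho)$ be the set of indices $i$ such that $\rho$ is
not contained in $H_{i}$.

Fix an integer $j$ with $0 \leq 2j \leq n$, and let $K$ be a subset of
$[n]$ of size $2j$. We claim that there is a vertex or an edge $\rho$ with
$F(\rho) \subseteq K$ and $|F(\rho)| \geq j$. Let $\tau$ be the lifted
simplex that contains the point $\frac{1}{2}\one_{K}$ in its relative
interior. The lifted hyperplanes are subcomplexes. Thus on $\tau$ we have
$y_{i} = 0$ for $i \notin K$, and $0 \leq y_{i} \leq 1$ for $i \in K$.

Choose two vertices $u$ and $v$ of $\tau$ independently, using the
barycentric coordinates of $\frac{1}{2}\one_{K}$ as probabilities. Let
$\rho$ be the image on the torus of the vertex or edge that they span. Then
$F(\rho) \subseteq K$. For $i \in K$ the random variable $y_{i}(u)$ lies in
$[0,1]$ and has mean $1/2$. Hence it takes each of the values $0$ and $1$
with probability at most $1/2$. The index $i$ is missing from $F(\rho)$
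only when $y_{i}(u)$ and $y_{i}(v)$ are both $0$ or both $1$, and this has
probability at most $1/4+1/4$. Thus the expected size of $F(\rho)$ is at
least $j$, proving the claim.

A set with at least $j$ elements is contained in at most $\binom{n-j}{j}$
of the sets $K$. Therefore
$$   f_{0} +f_{1} \geq \frac{\binom{n}{2j}}{\binom{n-j}{j}}
     = \frac{\binom{n}{j}}{\binom{2j}{j}}
     \geq \binom{n}{j} \cdot 4^{-j} . $$
The $n+1$ numbers $\binom{n}{j} 4^{-j}$ sum to $(5/4)^{n}$, and their
maximum is attained at an index $j \leq (n+1)/5 \leq n/2$. This gives the
first inequality. The second follows from $f_{0} + f_{1} \leq f_{0}^{2}$.
\end{proof}

Combining Theorems~\ref{theorem_main} and~\ref{theorem_lower}, we obtain
the following.

\begin{corollary}
For all large $n$, the least number of vertices of a linear triangulation
of $T^{n}$ that refines an essential toric arrangement lies between
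$1.118^{n}$ and $1.9996^{n}$.
\end{corollary}

\section{Concluding remarks}

Several natural questions remain.
\begin{itemize}
\item[(i)] What is the limit of $N(n)^{1/n}$? In particular, is it greater
than $1$? By Theorem~\ref{theorem_lower}, linear triangulations of
subexponential size cannot refine essential toric arrangements.
\item[(ii)] What is the smallest $n$ with $N(n) < 2^{n+1}-1$? Our method
does not decide whether $N(3) = 15$.
\item[(iii)] What is the least $k$ for which
Theorem~\ref{theorem_product} holds with $q$ classes? Is it bounded by a
polynomial in $q$?
\item[(iv)] For large $k$, in what fraction of the positions can the two
ends of every edge be forced to have letters from the same class? Products
of the triangulations in Theorem~\ref{theorem_product} achieve $3^{1-q}$.
Can one approach $1/q$, the fraction attained by two independent words
with uniformly random classes?
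\end{itemize}

Progress on (iii) for $q = 5$ would lower the constant $1.9996$ directly.
With only four classes, Lemma~\ref{lemma_two_steps} would call for binary
codes of relative distance close to $1/2$. By the Plotkin
bound~\cite{MacWilliams_Sloane} such codes have rate tending to zero, and
so they give no exponential saving.

The flag $f$-vector of a regular toric arrangement is determined by its
intersection poset~\cite{Ehrenborg_Readdy_Slone}. The face numbers of our
triangulations depend in addition on the height function of
Section~\ref{section_products}. It would be interesting to compute them for
an explicit choice of heights.

\end{document}
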